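# On harmonic maps of low degree from compact Riemann surfaces to the sphere

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

This paper deals with the following question. Given a compact Riemann surface $\Sigma$ of genus $p$ and an integer $d$, is there a harmonic map $u:\Sigma\to S^2$ of degree $d$?

We may assume $d\ge0$. For $d=0$ there are the harmonic maps into a great circle. For $d\ge p$, Eells and Wood [EW] showed that every harmonic map is holomorphic, so the answer is classical. There remains the range
$$p\ge 2,\qquad 1\le d\le p-1 .$$
Here the infimum of the energy is attained only by holomorphic maps, and these need not exist. For $d=1$ they never do.

Lemaire [Le] found, for each such $p$ and $d$, special Riemann surfaces with reflection symmetries which carry a nonholomorphic harmonic map of degree $d$. For $d=p-1$, further particular conformal types arise from Gauss maps of periodic surfaces of constant mean curvature (CMC), such as those of Lawson [La]. Ammann [Am] prescribes the conformal type and obtains periodic branched CMC-surfaces. He has to assume a strict inequality for a Dirac eigenvalue, and the branch points, which change the degree, are not excluded. The existence problem for a given $\Sigma$ goes back to [EW] and [Le]; see the surveys [EL1, EL2]. As far as we know, it has remained open even for $p=2$, $d=1$.

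We solve it completely in genus two, and for generic $\Sigma$ in every genus:

**(A)** *For each $p\ge2$ there is an open dense subset of the Teichmüller space $\mathcal T_p$ on which nonholomorphic harmonic maps of all degrees $1,\dots,p-1$ exist. On a residual subset there are infinitely many of each degree, with unbounded energy.*

**(B)** *Every hyperelliptic surface of genus $p\ge 2$ carries a nonholomorphic harmonic map of degree $p-1$. In particular, every surface of genus two carries a harmonic map of degree one.*

We do not settle the problem for every individual surface of genus $p\ge3$.

A related setting appears in the work of Dorfmeister and Haak [DH]. They fix the Riemann surface and replace the CMC-immersion by the linear system for its extended frame. A symmetry then becomes a monodromy matrix $\chi(\gamma,\lambda)$, and one has to make $\chi$ unitary for $|\lambda|=1$ and trivial at one value of $\lambda$. They also point out that such a system can be regular at a branch point of the surface. A harmonic map on $\Sigma$ is what one obtains if only the rotational part of the monodromy has to vanish. We use a spinor system in which both conditions on $\chi$ are built in. A branched cover of the cylinder is then a regular solution. We deform it so that its branch points disappear, and each of them contributes one to the degree.

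In Chapter 2 we set up the linear system. In Chapter 3 we show that nondegenerate branched covers of the cylinder exist on a dense set of Riemann surfaces. In Chapter 4 we remove their branch points and prove (A) (Theorem 4.3). Chapter 5 uses the hyperelliptic symmetry and an inequality between periods to prove (B) (Theorem 5.5). Chapter 6 collects the consequences for homotopy classes and for CMC-surfaces.

Several tools come from elsewhere. The spinor equation of Chapter 2 is a version of the known Weierstrass representation for CMC-surfaces [Ke, Ta], and the loop of flat connections is that of [Uh, Hi]. Chapter 5 uses the approximation of Sacks and Uhlenbeck [SU] and an equivariant form of a construction of Brezis–Coron [BC] and Jost [Jo].

## 2 Harmonic maps and their linear system

**2.1** We identify $S^2$ with $\mathbb C\cup\{\infty\}$. Integrating with respect to Lebesgue measure in local coordinates $z$, we put
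$$E'(u)=4\int_\Sigma\frac{|u_z|^2}{(1+|u|^2)^2},\qquad E''(u)=4\int_\Sigma\frac{|u_{\bar z}|^2}{(1+|u|^2)^2}.$$
The energy is $E=E'+E''$. The difference of the two integrands is the pullback of the area form, so
$$E'(u)-E''(u)=4\pi\deg u. \tag{2.1.1}$$
The map $u$ is harmonic iff $g=\overline{u_{\bar z}}/(1+|u|^2)^2$ satisfies the Euler–Lagrange equation of $E''$,
$$g_{\bar z}=-\frac{2\bar u\,u_{\bar z}}{1+|u|^2}\,g. \tag{2.1.2}$$

**2.2** For $\psi=(\psi_1,\psi_2)^\top$ we write $\psi^\perp=(-\bar\psi_2,\bar\psi_1)^\top$ and $\psi^\#=(-\psi_2,\psi_1)$. Let $L$ be a holomorphic line bundle on $\Sigma$, and let $K$ be the canonical bundle. For smooth sections $\psi$ of $L\otimes\mathbb C^2$ and $\sigma$ of $KL^{-2}$ we consider the system
$$\bar\partial\psi=\bar\sigma|\psi|^2\psi^\perp,\qquad \bar\partial\sigma=0. \tag{2.2.1}$$
It is invariant under $SU(2)$, acting on $\psi$, and under $(\sigma,\psi)\mapsto(c^{-2}\sigma,c\psi)$, $c\in\mathbb C^*$.

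**Lemma:** *Assume that $\psi$ has no zeros and satisfies the first equation of (2.2.1). Then $u=\psi_2/\psi_1$ has degree $\deg L$, and*
$$u_{\bar z}=\bar\sigma|\psi|^4/\psi_1^2,\qquad E''(u)=4\int_\Sigma|\sigma|^2|\psi|^4. \tag{2.2.2}$$
*The map $u$ is harmonic iff $\sigma$ is holomorphic. Every smooth map $\Sigma\to S^2$ arises in this way.*

*Proof:* The section $\psi$ identifies $L^{-1}$ with the pullback of the tautological bundle, which gives the degree. The quotient rule gives (2.2.2), that is, $g=\sigma\psi_1^2$. Since $(\psi_1)_{\bar z}=-\bar\sigma|\psi|^2\bar\psi_2$, Eq. (2.1.2) reduces to $\sigma_{\bar z}\psi_1^2=0$.

Conversely, given $u$, let $L=u^*\mathcal O(1)$ and let $\psi$ be the tautological section. There is a unique $\bar\partial$-operator on $L$ for which $\bar\partial\psi$ is orthogonal to $\psi$. The first equation of (2.2.1) then defines $\sigma$. $\square$

In particular we recover the following fact from [EW]. If $u$ is harmonic of degree $d$ and not holomorphic, then $\bar\partial u$ has $2(p-1-d)$ zeros, counted with multiplicity.

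**2.3** Let now $\psi$ and $\sigma$ be arbitrary, and put
$$R_1=\bar\partial\psi-\bar\sigma|\psi|^2\psi^\perp,\qquad R_2=\bar\partial\sigma,\qquad \Phi=\sigma\,\psi\psi^\# .$$
Then $\Phi$ is the coefficient of a $(1,0)$-form with nilpotent values. From $(\psi^\perp)^\#=-\psi^*$ and $(\psi^\#)^*=\psi^\perp$ we get
$$\Phi_{\bar z}-[\Phi^*,\Phi]=R_2\,\psi\psi^\#+\sigma\,(R_1\psi^\#+\psi R_1^\#). \tag{2.3.1}$$

For a solution of (2.2.1) the left side vanishes. This is the integrability condition of
$$F^{-1}dF=(1-\lambda^{-1})\Phi\,dz-(1-\lambda)\Phi^*d\bar z,\qquad\lambda\in S^1 .$$
The solution $F$ on the universal cover, normalized to $I$ at a base point, is the extended frame. Under deck transformations it satisfies
$$F\circ\gamma=\chi(\gamma,\lambda)F,\qquad \chi(\gamma,\lambda)\in SU(2),\qquad\chi(\gamma,1)=I .$$
The derivative $\Psi$ of $F$ with respect to $\arg\lambda$ at $\lambda=1$ takes values in $\mathfrak{su}(2)\cong\mathbb R^3$, and
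$$d\Psi=i(\Phi\,dz+\Phi^*d\bar z). \tag{2.3.2}$$
Since $\Phi^2=0$ and $\Psi_{z\bar z}=-i[\Psi_{\bar z},\Psi_z]$, the map $\Psi$ is conformal with nonzero constant mean curvature. Its branch points are the zeros of $\sigma$ and $\psi$. Note that the system (2.2.1) remains regular at these points.

We will use a second consequence of (2.3.1). The integral of $\Phi_{\bar z}$ over $\Sigma$ vanishes, and $[\Phi^*,\Phi]$ is Hermitian. Define the real linear map $\Pi_{\sigma,\psi}$ by letting $\Pi_{\sigma,\psi}(R_1,R_2)\in\mathfrak{su}(2)$ be the skew-Hermitian part of the integral of the right side of (2.3.1). Then, for all $\sigma$ and $\psi$,
$$\Pi_{\sigma,\psi}\big(\bar\partial\psi-\bar\sigma|\psi|^2\psi^\perp,\ \bar\partial\sigma\big)=0. \tag{2.3.3}$$

## 3 Branched covers of the cylinder

**3.1** Throughout Chapters 3 and 4 we fix $p\ge2$ and $1\le d\le p-1$.

**Definition:** A *cylinder datum* is a pair $(\Sigma,\omega)$, where $\omega=dx+i\,dy$ is a holomorphic one-form with $p-1$ distinct double zeros $q_1,\dots,q_{p-1}$, and all periods of $dx$ lie in $4\pi\mathbb Z$.

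The metric $|\omega|^2$ is flat, with cone angle $6\pi$ at each $q_i$. The *radius* of the datum is the supremum of all $R$ for which the discs of radius $R$ around the $q_i$ are disjoint embedded cones. In these discs we normalize $x+iy$ to vanish at $q_i$ and write $x+iy=z^3=re^{i\phi}$. We fix a function $\rho(r)$ which equals $1$ for $r\le1$ and $0$ for $r\ge2$.

**Lemma:** *Let $O\subset\mathcal T_p$ be open and nonempty. There are cylinder data of arbitrarily large radius with $\Sigma\in O$.*

*Proof:* Consider the pairs $(\Sigma,\omega)$, where $\Sigma$ is marked and $\omega$ has $n$ zeros of prescribed orders. They form a complex manifold of dimension $2p+n-1$, on which the periods relative to the zeros are local coordinates (see [KZ]).

Every $\Sigma$ has an odd theta characteristic, hence a form $\omega\ne0$ all of whose zeros have even order. If $n<p-1$, the corresponding manifolds have dimension less than $3p-3$ after division by $\mathbb C^*$. They therefore project to a null set in $\mathcal T_p$. So some $\Sigma\in O$ has a form with $p-1$ double zeros.

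After a small change of the period coordinates, the periods of $\operatorname{Re}\omega$ lie in $4\pi\mathbb Q$. Now multiply $\omega$ by a suitable large integer. $\square$

**3.2** Let $(\Sigma,\omega)$ be a cylinder datum. Put $D=q_1+\dots+q_d$ and $L=\mathcal O(D)$, and let $s$ be the canonical section of $L$. We define
$$n=\tfrac1{\sqrt2}\,(e^{-ix/2},e^{ix/2})^\top,\qquad \psi_0=s\,n,\qquad \sigma_0=-\tfrac i4\,\omega/s^2 .$$
Since $dn=\frac i2\,dx\;n^\perp$, this is a solution of (2.2.1). The surface (2.3.2) is a branched cover of a cylinder, and $\psi_2/\psi_1=e^{ix}$. Note that $\psi_0$ vanishes on $D$, while $\sigma_0$ does not.

To vary $L$, we add a harmonic $(0,1)$-form $\eta$ to its $\bar\partial$-operator. For $X=(\eta,\sigma,\psi)$ we put
$$\mathcal F(X)=\big(\bar\partial\psi+\eta\psi-\bar\sigma|\psi|^2\psi^\perp,\ \ \bar\partial\sigma-2\eta\sigma\big).$$
We take $\sigma,\psi$ in the Sobolev space $H^6$, so that $\mathcal F$ is a smooth map into $H^5$. Its zeros are smooth by elliptic regularity.

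We also allow the complex structure to vary in a smooth finite-dimensional family of Beltrami differentials $\mu$ which vanish near all $q_i$. The smooth bundle $L$ and the section $s$ are kept, and $s$ is declared holomorphic. We identify the canonical bundles by projection, and the forms $\eta$ by the cohomology classes of their real parts. This gives a smooth map $\mathcal F(\mu,X)$ between fixed spaces.

Let $\mathcal L$ be the derivative of $\mathcal F$ with respect to $X$ at $\mu=0$, $X_0=(0,\sigma_0,\psi_0)$. By Riemann–Roch, $\mathcal L$ is a Fredholm operator of real index
$$4(d+1-p)+2(p-1-2d)+2p=2. \tag{3.2.1}$$
Its kernel contains the five-dimensional tangent space of the orbit of $\mathbb C^*\times SU(2)$.

For a variation $\dot X$ we write
$$\dot\psi=s\,\big(\alpha\,n+\tfrac i2\,v\,n^\perp\big),\qquad v=a+ib .$$
Then $iv$ is the variation of $w=\log(\psi_2/\psi_1)$. We call $v$ a *Jacobi field* if, away from the $q_i$,
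$$\Delta a=0,\qquad \Delta b+b=0,\qquad \Delta=\partial_x^2+\partial_y^2 . \tag{3.2.2}$$
The action of $SU(2)$ produces the real linear combinations of $1$, $i\cos x$, $i\sin x$. We call these Jacobi fields *trivial*.

**Lemma:** *Let $\dot X\in\ker\mathcal L$. Then $v$ is a Jacobi field, smooth on $\Sigma\setminus D$. At each point of $D$,*
$$zv\ \text{ is smooth},\qquad v_{\bar z}=O(|z|). \tag{3.2.3}$$
*If $v$ is trivial, then $\dot X$ is tangent to the orbit of $\mathbb C^*\times SU(2)$.*

*Proof:* Up to terms which are linear in $\mathcal F$, we have
$$w_{\bar z}=4\cosh^2(\operatorname{Re}w)\,\overline{\sigma\psi_1\psi_2},\qquad(\sigma\psi_1\psi_2)_{\bar z}=|\sigma|^2|\psi|^2(|\psi_1|^2-|\psi_2|^2).$$
The variation of $\sigma\psi_1\psi_2$ is $\frac12s^2(\dot\sigma+2\alpha\sigma_0)$. Linearizing, we obtain
$$i\,v_{\bar z}=2\,\overline{s^2(\dot\sigma+2\alpha\sigma_0)},\qquad\big(s^2(\dot\sigma+2\alpha\sigma_0)\big)_{\bar z}=\tfrac18|\omega|^2b. \tag{3.2.4}$$
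Together these give $\Delta v=-ib$, which is (3.2.2). Since $s\alpha$ and $sv$ are smooth, the first equation gives (3.2.3).

For the last claim we may assume $v=0$. Then $\dot\sigma=-2\alpha\sigma_0$. As $\sigma_0\ne0$ on $D$, the function $\alpha$ is smooth on all of $\Sigma$. The component along $n$ of the first linearized equation is $\bar\partial\alpha+\dot\eta=0$. Therefore $\dot\eta=0$ and $\alpha$ is constant. $\square$

The proof of (3.2.3) is local. It also applies to solutions of the equation linearized in $(\mu,X)$, because $\mu$ vanishes near $D$.

**3.3** We need an estimate on the cone $x+iy=z^3$. We write $v\cdot v'=\operatorname{Re}(v\bar v')$. If $v$ satisfies (3.2.2), then the one-form
$$T(v)=(|v_x|^2-|v_y|^2-b^2)\,dx+2\,v_x\cdot v_y\,dy$$
is closed. We define the quadratic form
$$B(v)=\int_{r=1}\big(v\cdot v_r\,d\phi+y\,T(v)\big).$$

**Lemma:** *There is $R_0\ge2$ with the following property. Let $v$ solve (3.2.2) for $0<r\le R_0$, and let $v=\epsilon/z+O(1)$ at the vertex, $\epsilon\in\mathbb C$. Then*
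$$B(v)+\int_{1<r<R_0}|v_y|^2\,dx\,dy\ \ge\ 0 .$$
*If the integral vanishes, then $\epsilon=0$.*

*Proof:* A bounded solution is smooth in $z$, so its gradient is $O(r^{-2/3})$. For such a solution Stokes' theorem gives
$$B(v)=\int_{r<1}(|\nabla v|^2-b^2)-\int_{r<1}(|v_x|^2-|v_y|^2-b^2)=2\int_{r<1}|v_y|^2\ge0. \tag{3.3.1}$$

In general, separation of variables gives
$$a=\operatorname{Re}\sum_\nu a_\nu r^\nu e^{i\nu\phi},\qquad b=\operatorname{Re}\sum_\nu b_\nu J_\nu(r)e^{i\nu\phi},\qquad\nu\in\tfrac13\mathbb Z,\ \ \nu\ge-\tfrac13 .$$
Here $J_\nu$ is the Bessel function, $a_{-1/3}=\epsilon$, and $b_{-1/3}$ is a fixed nonzero multiple of $\epsilon$. Let $v^s$ be the term with $\nu=-1/3$, and put $v^0=v-v^s$. By (3.3.1),
$$B(v)\ge B'(v):=2B(v^0,v^s)+B(v^s).$$

Let $\mathcal V$ be the finite-dimensional space of those solutions of the above form which contain only terms with $\nu\notin\mathbb Z$, $\nu<5$. Let $v'$ be the component of $v$ in $\mathcal V$. In polar coordinates, the coefficients of $B$ have integer angular frequencies of size at most $4$. The frequencies of $v^s$ are $\pm1/3$. Hence $B'(v)=B'(v')$.

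The recursion formulas for Bessel functions give
$$a_y=\operatorname{Re}\sum_\nu i\nu a_\nu r^{\nu-1}e^{i(\nu-1)\phi},\qquad b_y=\operatorname{Re}\sum_\nu\tfrac i2(b_{\nu+1}+b_{\nu-1})J_\nu(r)e^{i\nu\phi}.$$
Let $P$ be the projection onto the angular frequencies which are not integers and have size less than $4$. Then $Pv_y=Pv'_y$.

We claim that $Pv'_y\in L^2(\{r>1\})$ implies $v'=0$. For $\nu\notin\mathbb Z$, no nontrivial combination of $J_\nu$ and $J_{-\nu}$ lies in $L^2((1,\infty),r\,dr)$. Hence $b_{\nu+1}+b_{\nu-1}=0$ for all nonintegral $\nu<4$. Since $b_\nu=0$ for $\nu<-1/3$, all coefficients $b_\nu$ of $v'$ vanish by induction. In particular $\epsilon=0$. The remaining terms of $a_y$ involve the powers $r^{\nu-1}$ with $\nu>0$. No nontrivial combination of these is square integrable, and the claim follows.

Thus the quadratic forms $\int_{1<r<R}|Pv'_y|^2$ on $\mathcal V$ increase with $R$ and tend to infinity at each $v'\ne0$. The divergence is uniform on the compact unit sphere of $\mathcal V$. For large $R_0$ the form is therefore positive definite and dominates $|B'|$. Since $P$ is an orthogonal projection, both statements follow. $\square$

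**3.4** Let $(\Sigma,\omega)$ have radius greater than $R_0$. We stretch it in the direction of $y$, leaving it unchanged near the zeros:
$$\omega_t=\omega+it\beta,\qquad\beta=dy-\sum_i d(\rho\,y).$$
The sum runs over the discs around the $q_i$. The closed form $\beta$ vanishes for $r\le1$. For small $t$, the form $\omega_t$ is holomorphic for a unique complex structure $\Sigma_t$. Since $\operatorname{Re}\omega_t=dx$, the pair $(\Sigma_t,\omega_t)$ is again a cylinder datum.

**Lemma:** *Let $v_t$ be a smooth family of Jacobi fields for $(\Sigma_t,\omega_t)$. Assume that either all $v_t$ are smooth on $\Sigma$, or they come from a smooth family in $\ker\mathcal L_t$. Then $v=v_0$ is trivial.*

*Proof:* Equations (3.2.2) belong to the quadratic form
$$Q_t(v)=\int(|\nabla v|^2-b^2)$$
of the metric $|\omega_t|^2$. The derivative $\dot Q$ at $t=0$ is supported in $\Sigma_1=\Sigma\setminus\bigcup_i\{r<1\}$.

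Differentiate the equation for $v_t$, pair it with $v$, and apply Green's formula outside the discs $|z|<\delta$. This expresses $\dot Q(v)$, up to sign, as the sum of the integrals of $\dot v\cdot\partial_\nu v-v\cdot\partial_\nu\dot v$ over the circles $|z|=\delta$, where $\partial_\nu$ is the normal derivative.

These integrals tend to zero with $\delta$. This is clear where $v_t$ is smooth. At a point of $D$, condition (3.2.3) and Taylor's formula show that $v$ and $\dot v$ have the form
$$c_{-1}z^{-1}+c_0+c_1z+O(|z|^2),$$
where the remainder has gradient $O(|z|)$. The boundary integral vanishes for any two meromorphic functions, and the remainders contribute $O(\delta)$. Hence $\dot Q(v)=0$.

Write $\beta=\beta_1dx+\beta_2dy$. To first order in $t$, the area form is $(1+t\beta_2)\,dx\wedge dy$, and $\partial_x-t\beta_1\partial_y$, $(1-t\beta_2)\partial_y$ is an orthonormal frame. This gives
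$$\dot Q(v)=\int_{\Sigma_1}T\wedge\beta=\int_{\Sigma_1}T\wedge dy-\sum_i\int_{r=1}y\,T ,$$
where we used $dT=0$. Moreover,
$$T\wedge dy=(|\nabla v|^2-b^2-2|v_y|^2)\,dx\wedge dy,\qquad\int_{\Sigma_1}(|\nabla v|^2-b^2)=-\sum_i\int_{r=1}v\cdot v_r\,d\phi .$$
Writing $B_i$ for the form $B$ at $q_i$ and using Lemma 3.3, we arrive at
$$0=2\int_{\Sigma_1}|v_y|^2+\sum_iB_i(v)\ \ge\ \int_{\Sigma_1}|v_y|^2 .$$

So $v_y=0$ on $\Sigma_1$. By Lemma 3.3, $v$ is bounded, and hence smooth on $\Sigma$. The harmonic function $a$ is therefore constant. On some open set $b$ is a combination of $\cos x$ and $\sin x$. By unique continuation this holds on all of $\Sigma$. $\square$

**3.5** We call a cylinder datum *nondegenerate* if $\dim\ker\mathcal L=5$ and every Jacobi field which is smooth on $\Sigma$ is trivial.

**Proposition:** *Let $O\subset\mathcal T_p$ be open and nonempty, and let $R\ge R_0$. There is a nondegenerate cylinder datum of radius greater than $R$ with $\Sigma\in O$.*

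*Proof:* By Lemma 3.1 there are data of radius greater than $R$ with $\Sigma\in O$. Choose one for which the sum of $\dim\ker\mathcal L$ and the dimension of the space of smooth Jacobi fields is minimal.

For small $t$, the data $(\Sigma_t,\omega_t)$ of Section 3.4 are competitors. Both spaces are kernels of smooth families of Fredholm operators, so their dimensions are upper semicontinuous in $t$. By minimality they are constant near $t=0$. Hence both kernels form smooth vector bundles, and each element at $t=0$ extends to a smooth family. Lemmas 3.4 and 3.2 finish the proof. $\square$

## 4 Removing the branch points

**4.1** Let $(\Sigma,\omega)$ be a nondegenerate cylinder datum of radius greater than $R_0$. For $c\in\mathbb C^d$, let $h_c$ be the function which equals $c_i\rho z$ in the disc around $q_i$, $i\le d$, and vanishes elsewhere. We put
$$\mu_c=\bar\partial h_c/\omega .$$

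Choose a finite-dimensional space $\mathcal P$ of smooth Beltrami differentials vanishing near the $q_i$. We require that it contains all $\mu_c$ and that $\mu\mapsto\Sigma_\mu\in\mathcal T_p$ is a submersion at $0$. This is possible, because a holomorphic quadratic differential which annihilates all Beltrami differentials vanishing near the $q_i$ is zero.

**Lemma:** *For small $\mu\in\mathcal P$ there is a smooth family $X(\mu)$ with $X(0)=X_0$ and $\mathcal F(\mu,X(\mu))=0$.*

*Proof:* By (2.3.3) there are linear maps $\Pi_{\mu,X}$ with values in $\mathfrak{su}(2)$, depending smoothly on $(\mu,X)$, such that
$$\Pi_{\mu,X}\,\mathcal F(\mu,X)=0 .$$
Differentiation gives $\Pi_0\mathcal L=0$, where $\Pi_0=\Pi_{0,X_0}$.

The map $\Pi_0$ is onto. Indeed, $R_2$ is arbitrary in (2.3.1), and the matrices
$$nn^\#=\frac12\begin{pmatrix}-1&e^{-ix}\\-e^{ix}&1\end{pmatrix}$$
span $\mathfrak{sl}(2,\mathbb C)$. By (3.2.1) and nondegeneracy, the range of $\mathcal L$ has codimension three. So it equals $\ker\Pi_0$.

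Let $C$ be a complement of the range, and let $N$ be a closed complement of $\ker\mathcal L$. The implicit function theorem gives a smooth family $X(\mu)\in X_0+N$ with $\mathcal F(\mu,X(\mu))\in C$. For small $\mu$, the map $\Pi_{\mu,X(\mu)}$ is injective on $C$. Therefore $\mathcal F(\mu,X(\mu))=0$. $\square$

**4.2** Let $\psi(\mu)$ be the last component of $X(\mu)$. Outside small discs around the points of $D$ it has no zeros. Near $q_i$, $i\le d$, we trivialize $L$ such that $s=z$, and write
$$\psi(\mu)=\psi'n+\psi''n^\perp .$$
For $\mu=0$ we have $\psi'=z$ and $\psi''=0$. So $\psi'$ has exactly one zero $q_i(\mu)$ near $q_i$, which depends smoothly on $\mu$. We put
$$\epsilon_i(\mu)=\psi''(q_i(\mu)).$$
Then $\psi(\mu)$ is free of zeros iff all $\epsilon_i(\mu)$ are different from zero.

**Lemma:** *The real linear map $c\mapsto(d\epsilon_1(\mu_c),\dots,d\epsilon_d(\mu_c))$ is an automorphism of $\mathbb C^d$. Here the derivatives are taken at $\mu=0$.*

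*Proof:* Let $v$ be the function associated with $\dot X=dX(\mu_c)$. Then $d\epsilon_i(\mu_c)$ is the value of $\frac i2zv$ at $q_i$. Assume that all these values vanish. Then $v$ is bounded.

For small $t$, the closed form $\omega+t\,dh_c$ is holomorphic for a complex structure with Beltrami differential $t\mu_c+O(t^2)$. Hence $\exp i(x+t\operatorname{Re}h_c)$ is harmonic for this structure. Away from $D$, the functions $v$ and $\operatorname{Re}h_c$ therefore solve the same inhomogeneous linearized harmonic map equation.

It follows that $V=v-\operatorname{Re}h_c$ is a bounded Jacobi field. Its singularities are removable, so $V$ is trivial. Since $dx$ vanishes at $q_i$, we get $V_{\bar z}(q_i)=0$. On the other hand, (3.2.3) gives $V_{\bar z}(q_i)=-\bar c_i/2$. Thus $c=0$. $\square$

**4.3** We can now prove statement (A).

**Theorem:** *Let $p\ge2$ and $E_0>0$. There is an open dense subset of $\mathcal T_p$ such that each $\Sigma$ in it carries, for every $d=1,\dots,p-1$, a nonholomorphic harmonic map of degree $d$ with energy greater than $E_0$.*

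*Proof:* Fix $d$ and a nonempty open set $O\subset\mathcal T_p$. By Proposition 3.5 there is a nondegenerate datum with $\Sigma\in O$, whose radius we may take so large that
$$4\int|\sigma_0|^2|\psi_0|^4=\tfrac14\int|\omega|^2>E_0 .$$
By Lemma 4.2 there is $c$ with $d\epsilon_i(\mu_c)\ne0$ for all $i$. For small $t\ne0$, the section $\psi(\mu)$ then has no zeros for all $\mu$ in a neighbourhood of $t\mu_c$.

By Lemma 2.2, the map $\psi_2/\psi_1$ is harmonic on $\Sigma_\mu$ and has degree $\deg L=d$. By (2.2.2) it satisfies $E''>E_0$, so it is not holomorphic. The surfaces $\Sigma_\mu$ obtained in this way fill an open subset of $O$.

As $O$ was arbitrary, we get an open dense set for each $d$. We take their intersection. $\square$

Intersecting over $E_0=1,2,\dots$ gives the second part of (A).

## 5 Hyperelliptic symmetry

**5.1** Let $\Sigma$ be hyperelliptic of genus $p\ge2$, with involution $\iota$. We call $u:\Sigma\to S^2$ *odd* if $u\circ\iota=-u$. An odd map sends each of the $2p+2$ Weierstrass points to $0$ or $\infty$. Let $N(u)$ be the number of those sent to $\infty$. We record two facts.

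First,
$$\deg u\equiv N(u)\pmod 2. \tag{5.1.1}$$
To see this, perturb $u$ among odd maps so that $\infty$ is a regular value. The preimages which are not fixed by $\iota$ come in pairs. The same argument shows that an odd map $S^2\to S^2$ of degree zero sends both fixed points to the same pole.

Second, a nonconstant odd meromorphic function has degree at least $p+1$. Indeed, it takes one of the values $0$, $\infty$ at $p+1$ or more Weierstrass points.

Let $\mathcal C$ be the class of smooth odd maps with $\deg u=p-1$ and $N(u)=p+1$. We will minimize $E''$ in $\mathcal C$.

**5.2** The following operation raises the degree by one.

**Lemma:** *Let $u$ be smooth and odd, and let $w$ be a Weierstrass point. There are smooth odd maps $u_t$ of degree $\deg u+1$ such that $E''(u_t)\to E''(u)$ as $t\to0$. They send $w$ to the pole opposite to $u(w)$, and agree with $u$ at the other Weierstrass points. If $u$ is harmonic and $\bar\partial u(w)\ne0$, we can arrange that $E''(u_t)<E''(u)$.*

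*Proof:* Replacing $u$ by $1/u$ if necessary, we assume $u(w)=0$. Let $z$ be an odd coordinate at $w$. Let $\kappa$ be a radial cutoff function, equal to $1$ near $w$ and supported where $u$ is finite. We put
$$u_t=u+t\kappa/z,\qquad t\in\mathbb C^* .$$
This is a smooth odd map into $S^2$ of degree $\deg u+1$. Since $\bar\partial u_t$ stays bounded on the support of $\kappa$, dominated convergence gives $E''(u_t)\to E''(u)$.

Let $u$ be harmonic. We expand the integrand of $E''$ to first order in $t$. By (2.1.2), the linear term is $8\operatorname{Re}(tg\kappa/z)_{\bar z}$ for $z\ne0$. The remainder is bounded by a constant times $\min(|t/z|,|t/z|^2)$. Hence
$$E''(u_t)=E''(u)-8\pi\operatorname{Re}\big(t\,\overline{u_{\bar z}(w)}\big)+O\big(|t|^2\log\tfrac1{|t|}\big).$$
It remains to choose the argument of $t$. $\square$

**5.3** We write $\Sigma$ as
$$Y^2=\prod_{i=1}^{2p+1}(X-\xi_i),\qquad\sum_i\xi_i=0,\qquad S=\sum_i|\xi_i|^2 .$$
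Let $w_i$ be the Weierstrass point over $\xi_i$, and let $w_0$ be the one at infinity. At $w_0$ we use the coordinate $z$ with $X=z^{-2}$ and $Y\sim z^{-2p-1}$. For a form $\alpha$ which is holomorphic at $w_0$, we denote the value of $\alpha/dz$ there by $\alpha(w_0)$.

For each set $I\subset\{1,\dots,2p+1\}$ with $p$ elements we put
$$P_I=\prod_{i\in I}(X-\xi_i),\qquad\beta_I=P_I\,\frac{dX}{2Y},\qquad H_I=\frac i2\int_\Sigma[\beta_I]\wedge\overline{[\beta_I]} .$$
The form $\beta_I$ has double zeros at the $w_i$, $i\in I$. Its only pole is at $w_0$, and there is no residue. So it defines a cohomology class $[\beta_I]$. There is an odd coordinate $\zeta=z+O(z^3)$ with $\beta_I=d(1/\zeta)$.

The class $[\beta_I]$ is represented by the form which equals $d\bar\zeta/\delta^2$ for $|\zeta|<\delta$ and $\beta_I$ elsewhere. This has two consequences. The first is
$$\frac i2\int_{\Sigma\setminus\{|\zeta|<\delta\}}\beta_I\wedge\bar\beta_I=H_I+\frac\pi{\delta^2}. \tag{5.3.1}$$
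For the second, let $\alpha$ be a meromorphic form without residues, with at most double poles at the $w_i$, $i\in I$, and no other poles. Then
$$\int_\Sigma[\alpha]\wedge[\beta_I]=-2\pi i\,\alpha(w_0). \tag{5.3.2}$$
The poles of $\alpha$ do not contribute, because $\beta_I$ vanishes there.

**Proposition:** *There is a set $I$ with $H_I>0$.*

*Proof:* For holomorphic forms put $\|\eta\|^2=\frac i2\int\eta\wedge\bar\eta$. Let $m$ be the minimum of $\|\eta\|^2$ subject to $|\eta(w_0)|=1$.

We write $[\beta_I]=[\eta_I]+[\bar\vartheta]$ with holomorphic forms $\eta_I$ and $\vartheta$. The differences $\beta_I-\beta_{I'}$ are holomorphic. Therefore $\vartheta$ does not depend on $I$, and
$$\eta_I(w_0)=\sum_{i\in I}\xi_i+\text{const}.$$
Taking $\alpha=\vartheta$ in (5.3.2), we get $\|\vartheta\|^2=\pi\vartheta(w_0)$. Hence $\|\vartheta\|^2\le\pi^2/m$, and
$$H_I=\|\eta_I\|^2-\|\vartheta\|^2\ge m\,|\eta_I(w_0)|^2-\pi^2/m .$$
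Averaged over all $I$, the sum $\sum_{i\in I}\xi_i$ has mean zero and mean square
$$\frac{p}{2p+1}\,S-\frac{p-1}{2(2p+1)}\,S=\frac{p+1}{2(2p+1)}\,S>\frac S4 .$$
So it suffices to show that $m^2S\ge4\pi^2$.

A form with $|\eta(w_0)|=1$ can be written as $P\,dX/2Y$, where $P$ has degree $p-1$ and leading coefficient of modulus one. Then
$$\|\eta\|^2=\frac12\int_{\mathbb C}\frac{|P|^2}{\prod_i|X-\xi_i|}.$$
The mean of $\log|X-\xi|$ over the circle $|X|=r$ is $\log\max(r,|\xi|)$. This lies between $\log r$ and $\log r+|\xi|^2/(2er^2)$. By Jensen's inequality, the mean of the integrand over this circle is at least $r^{-3}\exp(-S/2er^2)$. Therefore
$$m\ge\pi\int_0^\infty r^{-2}\exp\Big(-\frac S{2er^2}\Big)dr=\frac\pi2\sqrt{\frac{2\pi e}S}.$$
This gives $m^2S\ge\pi^3e/2$, which exceeds $4\pi^2$ because $\pi e>8$. $\square$

**5.4** The period inequality yields a competitor of small energy.

**Proposition:** $\inf_{\mathcal C}E''<4\pi$.

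*Proof:* Choose $I$ with $H_I>0$. Consider the $2p$-dimensional space of forms
$$\alpha=\frac{P(X)}{P_I(X)}\frac{dX}Y,\qquad\deg P\le2p-1 .$$
They are odd, and have at most double poles without residue at the $w_i$, $i\in I$. An exact one would be the differential of an odd meromorphic function of degree at most $p$, so it is zero by Section 5.1. Hence these forms represent all of $H^1(\Sigma,\mathbb C)$.

We choose $\alpha$ with $[\alpha]=-[\bar\beta_I]$. Let $f$ be the odd function with $df=\alpha+\bar\beta_I$. By (5.3.2), $\pi\alpha(w_0)=H_I$. Near $w_0$ we therefore have
$$f=\frac1{\bar\zeta}+\frac{H_I}\pi\,\zeta+O(|\zeta|^3).$$
For small $\delta$ and $|\zeta|<\delta$, this implies $|f|^2\ge|\zeta|^{-2}+A$, where $A=3H_I/2\pi$.

For $t>0$, $tf$ is a smooth odd map into $S^2$. We estimate its energy outside the disc $|\zeta|<\delta$ by (5.3.1), and inside by the last inequality:
$$
\begin{aligned}
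E''(tf)&\le4t^2\Big(H_I+\frac\pi{\delta^2}\Big)+\int_{|\zeta|<\delta}\frac{4t^2|\zeta|^{-4}}{(1+t^2A+t^2|\zeta|^{-2})^2}\\
&=4t^2\Big(H_I+\frac\pi{\delta^2}\Big)+\frac{4\pi}{1+t^2A+t^2\delta^{-2}}\\
&=4\pi-2t^2H_I+O(t^4).
\end{aligned}
$$
So $E''(tf)<4\pi$ for small $t$.

Let $I'\subset I$ be the set of indices for which $f$ actually has a pole at $w_i$. These poles are positive preimages of $\infty$, and $w_0$ is a negative one. So $\deg(tf)=|I'|-1$ and $N(tf)=|I'|+1$. Applying Lemma 5.2 at the points $w_i$, $i\in I\setminus I'$, we obtain a map in $\mathcal C$ with $E''<4\pi$. $\square$

**5.5** We can now prove statement (B).

**Theorem:** *Every hyperelliptic Riemann surface of genus $p\ge2$ carries a nonholomorphic harmonic map of degree $p-1$ with energy less than $4\pi(p+1)$.*

*Proof:* Put $M=\inf_{\mathcal C}E''<4\pi$, and fix an $\iota$-invariant conformal metric. For $\tau>1$ we minimize $\int(1+|du|^2)^\tau$ among the odd maps in $W^{1,2\tau}$ with degree $p-1$ and $N=p+1$. Since $W^{1,2\tau}$ embeds compactly into $C^0$, a minimizer $u_\tau$ exists. By the principle of symmetric criticality [Pa], it is a critical point among all maps. Comparison with smooth maps in $\mathcal C$ gives
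$$\limsup_{\tau\to1}E''(u_\tau)\le M .$$
By [SU], a sequence $u_\tau$ with $\tau\to1$ converges in $C^1$, on compact subsets of the complement of a finite set, to a smooth harmonic map $u$. This map is odd, and $E''(u)\le M$.

Let $q$ be a point of the finite set, and let $U$ be a small disc around $q$, invariant under $\iota$ if $q$ is fixed. Joining $u_\tau|_U$ and $u|_U$ along the boundary by short geodesics, we obtain a map from $S^2$ to $S^2$. Along a subsequence its degree is a constant $d_q$.

On $U$, the integral $E''$ is at least the negative of the integral of the pulled back area form. If $d_q<0$, then shrinking $U$ would give $M\ge4\pi$. So all $d_q$ are nonnegative. By (2.1.1) we also have $\deg u\ge0$. Hence
$$\deg u=p-1-j,\qquad j=\sum_qd_q,\qquad0\le j\le p-1 .$$
By Section 5.1, $u$ and $u_\tau$ can differ at a Weierstrass point $w$ only if $d_w\ge1$. Together with (5.1.1), this shows that $l=|N(u)-(p+1)|$ satisfies
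$$l\le j,\qquad l\equiv j\pmod 2 .$$
A constant map has $l=p+1$, and a nonconstant odd holomorphic map has degree at least $p+1$. So $u$ is not holomorphic.

Suppose that $j>0$. By Section 2.2, $\bar\partial u$ has $2j$ zeros. At a Weierstrass point, $u$ or $1/u$ is an odd function of a local coordinate, so the order of the zero is even. Hence $\bar\partial u$ vanishes at no more than $j\le p-1$ Weierstrass points.

One of the two poles is the image of at least $p+1$ Weierstrass points. We choose $w$ among these with $\bar\partial u(w)\ne0$. Applying Lemma 5.2 at $w$ raises the degree by one, replaces $l$ by $|l-1|$, and makes $E''$ strictly less than $M$.

We apply the lemma $j-1$ more times, with arbitrarily small change of $E''$. Each time we use a Weierstrass point over a pole which is the image of at least $p+1$ of them. The resulting map has degree $p-1$ and $l=0$. It lies in $\mathcal C$ and has $E''<M$, a contradiction.

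Therefore $j=0$, and $u$ has degree $p-1$. Its energy is $4\pi(p-1)+2E''(u)<4\pi(p+1)$. $\square$

## 6 Two applications

**6.1** Every compact Riemann surface of genus $p$ has meromorphic functions of each degree $d\ge p+1$. It has one of degree $p$ if $p=2$ or if it is not hyperelliptic (see [ACGH]). Since every surface of genus two is hyperelliptic, Theorems 4.3 and 5.5 give the following.

**Corollary:** *Let $\Sigma$ be any compact Riemann surface of genus two, or any member of a suitable open dense subset of $\mathcal T_p$, $p\ge3$. Then every homotopy class of maps $\Sigma\to S^2$ contains a harmonic map.*

This is in contrast with the torus, where by [EW] the classes of degree $\pm1$ never contain one.

**6.2** Finally we turn to the setting of [DH]. For a nonholomorphic harmonic map of degree $p-1$, the section $\sigma$ has no zeros. Hence $\Phi$ has no zeros, and (2.3.2) defines an immersion. Its differential is invariant under the deck transformations, so the induced metric descends to $\Sigma$ and is complete.

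**Corollary:** *Let $\Sigma=\Gamma\backslash\mathcal D$ be hyperelliptic of genus $p\ge2$, or a member of the open dense set of Theorem 4.3, where $\mathcal D$ is the unit disk. Then there is a complete conformal immersion $\Psi:\mathcal D\to\mathbb R^3$ of nonzero constant mean curvature, without branch points, on which the Fuchsian group $\Gamma$ acts by translations.*

**Remark:** The group of translations need not be discrete. We also do not know whether the nowhere dense set left out in Theorem 4.3 contains a surface on which some degree $1\le d\le p-1$ is actually missing.
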